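\documentclass[11pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\ch}{\mathsf c}
\newcommand{\sh}{\mathsf s}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Transcendental abundance]{Transcendental abundance for hyperk\"ahler manifolds and the Brjuno condition}
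\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend generalized abundance for compact hyperk\"ahler manifolds from line bundles to the whole nef cone: if the periods satisfy Brjuno's condition, every nef $(1,1)$-class contains a closed positive current with continuous potentials. For K3 surfaces we prove a partial converse.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact irreducible hyperk\"ahler manifold of dimension $2n$, with symplectic form $\sigma$ and Beauville--Bogomolov--Fujiki form $q$. Engel and Mauri \cite[Thm.~1.1]{EM26} proved that every nef line bundle on $X$ is semiample. Line bundles span only countably many rays of the nef cone, and none if $X$ is very general. We treat the whole cone. The conclusion must be adjusted, since a nef class need not contain any smooth semipositive form \cite{FT18}. Its natural substitute is a positive current with continuous potentials.

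Fix a Ricci-flat K\"ahler form $\omega$, and normalize $q(\omega)=q(\Re\sigma)=1$. Write the Ricci-flat form in a K\"ahler class $\kappa$ as the $\omega$-harmonic representative of $\kappa$ plus $dd^c\varphi_\kappa$, with $\int\varphi_\kappa\,\omega^{2n}=0$. Fix a norm on $H^2(X,\bR)$, and put
\[
\varepsilon(H)\coloneqq\min\big(\{1\}\cup\{|q(\sigma,x)| : x\in H^2(X,\bZ),\ |x|\le H,\ q(\sigma,x)\ne0\}\big).
\]
We say that $X$ is \emph{Brjuno} if $\sum_{k\ge1}2^{-k}\log(1/\varepsilon(2^k))<\infty$. This is the small divisor condition of \cite{Brj71}.

\begin{theorem}[Transcendental abundance]\label{thm:main}
Let $X$ be a compact irreducible hyperk\"ahler manifold which is Brjuno. Then every nef class $\alpha\in H^{1,1}(X,\bR)$ contains a closed positive current with continuous potentials. More precisely, $\varphi_{\alpha+t\omega}$ converges uniformly as $t\to0$, and there is a constant $C$ such that
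\begin{equation}\label{eq:uniform}
\|\varphi_\kappa\|_\infty\le C\,q(\kappa,\omega)\quad\text{for every K\"ahler class }\kappa.
\end{equation}
\end{theorem}

\begin{corollary}
The conclusion of Theorem \ref{thm:main} holds for almost every fiber of the Kuranishi family of any compact irreducible hyperk\"ahler manifold, polarized or not.
\end{corollary}

\begin{proof}
The functions $t\mapsto q(\sigma_t,x)$, with $x$ integral, form a discrete subgroup of a finite-dimensional space of holomorphic functions. Locally, each nonzero one is therefore smaller than $\rho$ only on a set of measure at most $C\rho^\gamma$, with $C,\gamma>0$ fixed. By Borel--Cantelli, $1/\varepsilon(H)$ grows polynomially for almost every $t$.
\end{proof}

There is also a criterion for a single class on an arbitrary $X$. Nef classes with $q(\alpha)>0$ are semiample by \cite{HX26}, so let $\alpha$ be nef with $q(\alpha)=0$ and $q(\alpha,\omega)=1$. Let $r$ run through the primitive MBM classes, of any Hodge type, with $q(\omega,r)>0>q(\alpha,r)$; see \S\ref{sec:slices}. On a K3 surface, the MBM classes are the roots, i.e., the integral classes of square $-2$. Set
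\[
\beta_r\coloneqq|q(\alpha,r)|\log^+\frac{|q(\alpha,r)\,q(\omega,r)|}{|q(\sigma,r)|^2},\qquad \cB(\alpha)\coloneqq\sum_r\beta_r.
\]

\begin{theorem}[Brjuno criterion]\label{thm:class}
Let $X$ be any compact irreducible hyperk\"ahler manifold. If $\cB(\alpha)<\infty$, then $\varphi_{\alpha+t\omega}$ converges uniformly as $t\to0$. In particular, $\alpha$ contains a closed positive current with continuous potentials.
\end{theorem}

If $\alpha$ is proportional to the class of a line bundle, only finitely many $\beta_r$ are nonzero, so no arithmetic condition is visible in \cite{EM26}. In general one is needed, as in Yoccoz's theorem on quadratic polynomials \cite{Yoc95}.

\begin{theorem}[Converse for K3 surfaces]\label{thm:K3}
Let $X$ be a K3 surface, and let $\alpha$ be as above.
\begin{enumerate}
\item The Dirichlet energy of $\varphi_{\alpha+t\omega}$ stays bounded as $t\to0$ if and only if $\sum_r|q(\alpha,r)q(\omega,r)|\,\beta_r<\infty$. This holds whenever $\alpha$ contains a closed positive current with bounded potentials.
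\item Suppose that $\Re\sigma,\Im\sigma,\omega,\alpha$ span a rational subspace. Then $\alpha$ contains a closed positive current with bounded potentials if and only if it contains one with continuous potentials, if and only if $\cB(\alpha)<\infty$.
\item If $X$ has no $(-2)$-curves and satisfies \eqref{eq:uniform}, then $|q(\sigma,r)|\ge e^{-C|r|}$ for some $C$ and all roots $r$.
\end{enumerate}
\end{theorem}

For comparison with (3), $X$ is Brjuno as soon as $\varepsilon(H)\ge e^{-H/\log^2H}$ for large $H$. The weights in (1) are bounded on the nonzero terms, but they may tend to zero. We do not know whether $\cB(\alpha)<\infty$ is necessary for bounded potentials in general.

Tosatti conjectured that nef classes on Calabi--Yau manifolds contain currents with bounded potentials \cite[Conj.~3.7]{Tos21}. Rational classes are covered by \cite{EM26} and by the preprints \cite{OAIa,OAIb}. The positive results that we know for irrational isotropic classes come mainly from automorphisms \cite{Can01,CD23,FT23}. The closest is due to Filip and Tosatti \cite{FT23}, who obtain continuous potentials for nef $\bR$-divisors on projective K3 surfaces of Picard rank at least $3$ without $(-2)$-curves. Uniqueness of the current is studied in \cite{SSV,FO26}. Our theorems need no automorphisms, no projectivity, and no assumption on $b_2$.

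The strategy is to vary the complex structure together with the K\"ahler class. The classes $\Re\sigma,\Im\sigma,\omega,\alpha$ determine a hyperbolic $3$-space of hyperk\"ahler metrics, singular at a discrete set. The key point is that the oscillation $m$ of the second variation of the Ricci-flat potential satisfies $\Delta m\ge3m$ on this space; see \S\ref{sec:pde}. The maximum principle bounds $m$ by a Poincar\'e series over MBM classes, with the theorem of Engel--Mauri controlling the cusps; see \S\ref{sec:poincare}. Integrating this series along a geodesic produces $\cB(\alpha)$.

\section{Hyperbolic slices}\label{sec:slices}

If $b_2=3$, every nef class is a multiple of $\omega$, so assume $b_2\ge4$. Let $M$ be the manifold underlying $X$, let $\Lambda=H^2(M,\bZ)$, and let $\cM$ be the component of the marked moduli space containing $X$. We view periods as oriented positive planes $P\subset\Lambda_\bR$. Let $\Gamma$ be the monodromy group, and $\cR=-\cR\subset\Lambda$ the $\Gamma$-invariant set of primitive MBM classes. They have negative square, and we use them only through the following statement.

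\begin{theorem}[\cite{Ver13,Mar11,AV15,AV20}]\label{thm:torelli}
The group $\Gamma$ has finite index in $O(\Lambda)$. The points of $\cM$ with period $P$ correspond bijectively, via their K\"ahler cones, to the chambers cut out in the positive cone of $P^\perp$ by the hyperplanes $r^\perp$, $r\in\cR\cap P^\perp$. If $b_2\ge5$, then $\cR/\Gamma$ is finite.
\end{theorem}

Call a positive $3$-plane $W\subset\Lambda_\bR$ \emph{regular} if $W^\perp\cap\cR=\emptyset$, and \emph{singular} otherwise. A suitably oriented orthonormal frame of a regular $W$ is the triple of K\"ahler classes of a hyperk\"ahler structure, unique up to marked isomorphism. The metric $g_W$ depends only on $W$. By local Torelli and Yau's theorem, regularity is an open condition, and these structures locally form smooth families.

\begin{lemma}
The set $\cR/\Gamma$ is also finite if $b_2=4$.
\end{lemma}

\begin{proof}
The positive $3$-planes form a hyperbolic space, on which $\Gamma$ acts with finite covolume. The singular ones are the $r^\perp$ and form a closed set. It suffices to show that this set misses a horoball at each cusp and is discrete.

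Let $\ell\in\Lambda$ be isotropic. The periods for which $\ell$ bounds the positive cone form an affine line $\sigma_0+t\ell$, which is compact modulo the stabilizer of $\ell$. For very general $t$, the class $\ell$ is nef, and so defines a Lagrangian fibration \cite{EM26}. Its degenerate twistor deformations are K\"ahler \cite{SV24}. They form a family over the whole line, with $\ell$ nef on each fiber. Adding multiples of $\ell$ to K\"ahler classes, chosen locally continuously in $t$, gives a regular horoball.

Now let $W_0=r^\perp$, choose $0\ne h\in W_0\cap\Lambda$, and put $P_0=W_0\cap h^\perp$. Manifolds with period $P_0$ are projective of Picard rank $2$, so their chambers are locally finite near $h$; see \cite[Prop.~17]{HT09} and \cite[\S6]{Mar11}. Let $X^\pm$ be the two manifolds on which $h$ is nef, and deform them over the disk of periods $P_t\perp h$. By the base point free and vanishing theorems, $h$ is relatively semiample. It is ample on the very general fiber, hence for all small $t\ne0$. Any $W\neq W_0$ near $W_0$ has the form $P_t\oplus\bR\kappa$, where $\kappa$ lies between $h$ and a K\"ahler class of $X_t^+$ or $X_t^-$, and $(t,\kappa)\ne(0,h)$. So $W$ is regular.
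\end{proof}

Fix $B$ with $q\ge-B$ on $\cR$. Each $W$ defines a Euclidean norm $|x|^2=q(x_W)-q(x_{W^\perp})$, where subscripts denote orthogonal projections. If $r\in\cR$ is orthogonal to $W$, then $|r|^2\le B$. Hence the loci $\{W\perp r\}$ are locally finite.

\begin{definition}
A \emph{slice} is a subspace $E\subset\Lambda_\bR$ of signature $(3,1)$ containing a regular $3$-plane. Its positive $3$-planes $W$ form a hyperbolic space $\bH_E$, parametrized by their unit normals $e_0\in E$. Let $\cR_E$ be the set of $r\in\cR$, up to sign, with $q(r_E)<0$. For such $r$, put
\[
w_r\coloneqq\sqrt{-q(r_E)}\le\sqrt B,\qquad W_r\coloneqq E\cap r^\perp.
\]
\end{definition}

The $W_r$ are the singular points of $\bH_E$. They form a discrete set, and $|r_W|=w_r\sinh d(W,W_r)$.

Each geodesic of $\bH_E$ has the form $W_s=P\oplus\bR\kappa_s$, where $\kappa_s=\cosh s\,e_1+\sinh s\,e_0$ and $P=\langle e_2,e_3\rangle$, for a frame $(e_1,e_2,e_3)$ of $W_0$. We denote it by $P$. Along a regular segment, the $\kappa_s$ are K\"ahler classes on one complex manifold. Their Ricci-flat forms $\omega_s$ have a common volume form, and we write $\mu$ for the associated probability measure. So $\eta_s\coloneqq\dot\omega_s$ is closed and primitive, hence harmonic. Define $U_s$ by
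\[
\ddot\omega_s=\omega_s-dd^cU_s,\qquad \textstyle\int U_s\,d\mu=0,
\]
where $dd^c=2i\partial\bar\partial$. Differentiating $\operatorname{tr}_{\omega_s}\eta_s=0$ gives
\begin{equation}\label{eq:U}
\Delta_MU=2n-|\eta|^2 .
\end{equation}
Here $\eta$ is the $g_W$-harmonic representative of $e_0$. Thus $U=U_W$ depends only on $W\in\bH_E$, and not on the geodesic through it. The function
\[
m(W)\coloneqq\osc U_W=\max U_W-\min U_W\ \ge\|U_W\|_\infty
\]
is continuous in the pair $(E,W)$ for $W$ regular.

For $\kappa\in\langle e_0,e_1\rangle$, the $\omega_s$-harmonic representative is $H_s(\kappa)=q(\kappa,\kappa_s)\omega_s-q(\kappa,\dot\kappa_s)\eta_s$, so
\begin{equation}\label{eq:H}
\partial_sH_s(\kappa)=q(\kappa,\dot\kappa_s)\,dd^cU_s .
\end{equation}
In particular, $\omega_T=H_0(\kappa_T)+dd^cF_T$ and $H_T(\kappa_0)=\omega_0+dd^c\psi_T$, where
\begin{equation}\label{eq:F}
F_T\coloneqq-\int_0^T\sinh(T-s)\,U_s\,ds,\qquad \psi_T\coloneqq\int_0^T\sinh s\;U_s\,ds .
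\end{equation}

\begin{lemma}\label{lem:green}
Let $W_0$ be regular. There is a constant $C$, locally uniform in $W_0$, with the following properties.
\begin{enumerate}
\item $U_W\ge-Ce^{d(W_0,W)}$ for every regular $W\in\bH_E$.
\item If $(W_s)_{0\le s\le T}$ is regular and $H_0(\kappa_T)+dd^c\chi\ge0$, then $\osc F_T\le\osc\chi+Ce^T$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity, we may assume in (1) that $W=W_T$ ends a regular segment. We first bound the diameter; cf.~\cite{Tos09}. A distance function $f$ of $\omega_T$ satisfies $|df|^2_{\omega_0}\le\operatorname{tr}_{\omega_0}\omega_T$, and the right side has mean $2n\cosh T$. By the Poincar\'e inequality for $\omega_0$, the variance of $f$ is at most $Ce^T$. By Bishop--Gromov, $\diam(\omega_T)^2\le Ce^T$.

With respect to $\mu$, the Green function of a Ricci-flat metric is at least $-C_n\diam^2$ \cite[Thm.~3.2]{BM87}. So $\Delta_{\omega_T}f\ge-2n$ implies $f\le\int f\,d\mu+Ce^T$. Apply this to $-U_T$ and to $\chi-F_T$. Finally, the Green function of $\omega_0$ gives $F_T\le Ce^T$.
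\end{proof}

\section{Two subharmonic functions}\label{sec:pde}

Over a small open set of frames of regular points of $\bH_E$, take a smooth family of hyperk\"ahler structures $(g,I_i,\omega_i)$ on $M$, with $I_1I_2=I_3$ and $\omega_i=g(I_i\cdot,\cdot)$. Put $d_if\coloneqq\iota_{\nabla f}\omega_i$, which is $d^cf$ for $I_i$. The form $\eta=g(N\cdot,\cdot)$ has type $(1,1)$ for each $I_i$, so $N$ commutes with $I_i$. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.

The boost in the plane $\langle e_0,e_i\rangle$ and the rotation about $e_i$ both fix the period of $I_i$. Our family is pulled back from the Kuranishi family of $(M,I_i)$. So these two vector fields lift to vector fields $D_i$ and $R_i$ on the total space, which act on fiberwise forms by
\begin{gather*}
D_i\omega_i=\eta,\qquad D_i\omega_j=D_i\omega_k=0,\qquad D_i\eta=\omega_i-dd_iU,\\
R_i\omega_j=\omega_k,\qquad R_i\omega_k=-\omega_j,\qquad R_i\omega_i=R_i\eta=0 .
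\end{gather*}
They preserve $\mu$, and define a connection in the spirit of the harmonic lifts of Siu and Schumacher \cite{Sch12}. A lift is determined by its action on two of the $\omega_i$, because there are no holomorphic vector fields. Evaluating on the $\omega_i$, we find that brackets involving some $R_i$ are horizontal, that $[D_i,R_i]=0$, and that
\begin{equation}\label{eq:curv}
[D_i,D_j]=-R_k-I_k\nabla U .
\end{equation}
On functions on $\bH_E$, the operator $\sum D_i^2$ is the hyperbolic Laplacian $\Delta$. The next equation is a compact analogue of the Gibbons--Hawking equation; cf.~\cite{HKLR}.

\begin{proposition}\label{prop:U}
Put $\cD(W)\coloneqq\int|\nabla U|^2d\mu$. Then
\begin{equation}\label{eq:GH}
\sum_iI_i\nabla D_iU=3N\nabla U,\qquad \sum_iD_i^2U=3U-3|\nabla U|^2+3\cD .
\end{equation}
Consequently, if $\Delta f=3f$ on an open set of regular points, then $m-f$ has no positive local maximum there.
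\end{proposition}

\begin{proof}
Put $X_i=I_i\nabla U$. The Jacobi identity and \eqref{eq:curv} give $\sum D_iX_i=0$. We have $D_iI_i=0$ and $D_ig=-g(I_iN\cdot,\cdot)$, so $D_i\nabla U=\nabla D_iU+I_iN\nabla U$. This proves the first identity. Multiplying it by $I_k$, we get
\[
D_id_jU-D_jd_iU=d_jD_iU-d_iD_jU-2\iota_{X_k}\eta=dD_kU+\iota_{X_k}\eta .
\]
Apply $D_k$ and sum cyclically. By \eqref{eq:curv}, the left side becomes
\[
-\sum L_{X_k}d_kU=-3\,d|\nabla U|^2-\sum\iota_{X_k}dd_kU .
\]
The right side becomes $d\sum D_k^2U-3\,dU-\sum\iota_{X_k}dd_kU$. So the second identity holds up to a function constant on $M$, which we find by integrating.

Transport a maximum point $x_+$ and a minimum point $x_-$ of $U_W$ horizontally along the geodesics from $W$. Then $U(x_+)-U(x_-)$ is a smooth function which touches $m$ from below at $W$. By \eqref{eq:GH}, its Laplacian at $W$ is $3m(W)$. The last assertion follows.
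\end{proof}

We also need to pass from integrals of $U$ along geodesics to pointwise bounds. Fix a regular $O\in\bH_E$, and call $W$ \emph{visible} if the segment $OW$ is regular. For visible $W$ at distance $s$ from $O$, this segment defines functions $F$ and $\psi$ on $M$ by \eqref{eq:F}.

\begin{proposition}\label{prop:p}
The function $p_O(W)\coloneqq\osc\psi/\sinh^2s$, extended by $p_O(O)=m(O)/2$, is continuous and subharmonic on the set of visible points.
\end{proposition}

\begin{proof}
Continuity follows from \eqref{eq:F}. Write $\ch=\cosh s$ and $\sh=\sinh s$. Given a frame $(u_1,u_2,u_3)$ of $O$, mark the corresponding objects for $g_O$ by a superscript. The point at distance $s$ in the direction $u_1$ carries the triple
\[
\omega_1=\ch\,\omega_1^O+\sh\,\eta^O+dd_1F,\qquad\omega_2=\omega_2^O,\qquad\omega_3=\omega_3^O
\]
on the fixed manifold $M$. We have $d_1=d_1^O$, $\psi=\ch F-\sh\,\partial_sF$, and $\omega_1^O+dd_1\psi=\ch\,\omega_1-\sh\,\eta$.

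For $j=2,3$, let $\partial_j$ be the infinitesimal rotation $u_1\mapsto u_j$, $u_j\mapsto-u_1$. Then $[\partial_2,\partial_3]=R_1$ is the rotation about $u_1$. Put $Y_2=-I_3\nabla\psi$ and $Y_3=I_2\nabla\psi=I_1Y_2$. Evaluating on $\omega_2$ and $\omega_3$ shows that
\[
\partial_2+Y_2=\sh D_2+\ch R_3,\qquad\partial_3+Y_3=\sh D_3-\ch R_2 .
\]
Hence $(\partial_j+Y_j)\omega_1=\ch\,\omega_j$. By \eqref{eq:curv}, the vertical part of the bracket of these fields is
\[
Z\coloneqq\partial_2Y_3-\partial_3Y_2+[Y_2,Y_3]=-\sh^2I_1\nabla U .
\]
The relations $(\partial_j+Y_j)\omega_1=\ch\,\omega_j$ say that the $1$-forms
\[
\gamma_2\coloneqq\iota_{Y_2}\omega_1+\partial_2(d_1F)+d\partial_3F,\qquad\gamma_3\coloneqq\iota_{Y_3}\omega_1+\partial_3(d_1F)-d\partial_2F
\]
are closed on $M$. Since $\partial_j(d_1F)=d_j^OF+d_1\partial_jF$, we have $\gamma_3=-\gamma_2\circ I_1$. So $\gamma_2+i\gamma_3$ is a holomorphic $1$-form, and it vanishes. By Cartan's formula,
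\begin{align*}
\partial_2\iota_{Y_3}\omega_1-\partial_3\iota_{Y_2}\omega_1&=\iota_Z\omega_1+\ch(\iota_{Y_3}\omega_2-\iota_{Y_2}\omega_3)+d\big(\omega_1(Y_2,Y_3)\big)\\
&=d\big(\sh^2U-2\ch\psi+|\nabla\psi|^2\big).
\end{align*}
Since $\sh U=\partial_s\psi$, the equation $\partial_2\gamma_3=\partial_3\gamma_2$ reads
\[
\Delta_{S^2}F-\sh\,\partial_s\psi+2\ch\psi=|\nabla\psi|^2+h,
\]
with $h$ constant on $M$. Apply $\ch-\sh\,\partial_s$. The left side becomes
\[
\Delta_{S^2}\psi+\sh^2\partial_s^2\psi-2\sh\ch\,\partial_s\psi+2\psi=\sh^4\Delta(\psi/\sh^2).
\]
The term $(\ch-\sh\,\partial_s)|\nabla\psi|^2$ vanishes wherever $\nabla\psi=0$. So if $x_\pm$ are a maximum and a minimum point of $\psi$ at $W\ne O$, then $(\psi(x_+)-\psi(x_-))/\sh^2$ has zero Laplacian at $W$. This function touches $p_O$ from below at $W$. Hence $p_O$ is subharmonic away from $O$, and the point $O$ is removable.
\end{proof}

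\section{Counting MBM classes}\label{sec:count}

Fix a frame $(e_1,e_2,e_3)$ of a regular $W$, a unit normal $e_0$, and the slice $E=W\oplus\bR e_0$. Constants in this section are independent of $e_0$. Except in Proposition \ref{prop:sum}(2), they are locally uniform in $W$. For $x\in\Lambda_\bR$, put
\[
a=q(x,e_1+e_0),\quad b=q(x,e_1-e_0),\quad c=q(x,e_2+ie_3),\quad x'=x_{E^\perp}.
\]
Then $q(x_E)=ab+|c|^2$. Thus $r\in\cR_E$ satisfies $-ab=|c|^2+w_r^2$ and $|r'|^2\le B$.

Write $\#K$ for the number of points of $\Lambda$ in $K$. For a symmetric convex body $K$ and $t\ge1$, covering $tK$ by translates of $K/2$ gives
\begin{equation}\label{eq:cover}
\#(tK)\le Ct^{b_2}\,\#K .
\end{equation}

\begin{lemma}\label{lem:dich}
Let $K\subset\{|x|\le D,\ |x'|\le2\sqrt B\}$ be a symmetric convex body, and let $D,L\ge1$. Then either $L^{-1}K$ contains some $z\in\Lambda$ with $q(z)\ne0$, or $\#K\le CL^{b_2}D$.
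\end{lemma}

\begin{proof}
If there is no such $z$, the lattice points of $(2L)^{-1}K$ span an isotropic subspace $V$. On $V\cap e_0^\perp$, which has codimension at most one in $V$, we have $|x|^2=2|x'|^2$. So $V\cap K$ lies within bounded distance of a line, and contains at most $CD$ lattice points. Now use \eqref{eq:cover}.
\end{proof}

If $q(z)\neq0$, a progression $x+\bZ z$ contains at most $2B$ elements of $\cR$. This gives a power saving, which is a weak substitute for the upper bounds of \cite{EMM98}. Put $\epsilon=1/(b_2+1)$.

\begin{lemma}\label{lem:count}
For $H\ge1$ and $H^{-1/2}\le\vartheta\le1$, at most $C\vartheta^2H^{3-\epsilon}$ classes $r\in\cR_E$ satisfy $H\le|r|\le2H$ and $|c|\le2\vartheta H$.
\end{lemma}

\begin{proof}
These classes lie within bounded distance of the light cone of $E$, and are covered by $C\vartheta^2H^{3/2}$ balls of radius $\sqrt H$. If $r$ and $r_0$ lie in the same ball, then $r-r_0$ belongs to
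\[
K=\{|x|\le2\sqrt H,\ |x'|\le2\sqrt B,\ |q(x_E,r_0)|\le CH\}.
\]
This body lies within bounded distance of a $3$-dimensional subspace, so $\#(2K)\le CH^{3/2}$. Apply Lemma \ref{lem:dich} with $L=H^\epsilon$. In the first case, the points $r-r_0+jz$ with $0\le j\le L$ lie in $2K$, and each occurs at most $2B$ times. In both cases, the ball contains at most $CH^{3/2-\epsilon}$ classes.
\end{proof}

Put $G_k(t)=e^{-kt}/\sinh t$. As a radial function on $\bH_E$, it satisfies $\Delta G_k=(k^2-1)G_k$. Define
\[
\Pi(W)\coloneqq\sum_{r\in\cR_E}w_r\,G_2\big(d(W,W_r)\big).
\]
Each term is at most $w_r^4/|r_W|^3\le Cw_r^4|r|^{-3}$. By Lemma \ref{lem:count}, the series converges locally uniformly, and is continuous in $(E,W)$ for $W$ regular.

Next, put $K(Y,R,\rho)=\{|a|\le1/Y,\ |b|\le R^2Y,\ |c|\le\rho,\ |x'|\le1\}$. The following lemma uses Poisson summation as in \cite{Ban93}.

\begin{lemma}\label{lem:theta}
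For $k\ge1$, the sum of $|a(x)|$ over the lattice points of $\bigcup_{Y\ge Y_0}kK(Y,R,\rho)$ is at most $C_k\,\#K(Y_0,R,\rho)/Y_0$.
\end{lemma}

\begin{proof}
Let $Q_{Y_1,Y_2}=Y_1^2a^2+R^{-4}Y_2^{-2}b^2+\rho^{-2}|c|^2+|x'|^2$, and let $\Theta(Y_1,Y_2)=Y_2^{-1}\sum_\Lambda e^{-\pi Q_{Y_1,Y_2}}$. By Poisson summation, $\Theta$ is nonincreasing in $Y_2$. Differentiating $\Theta(Y,Y)$ therefore gives
\[
2\pi\int_{Y_0}^\infty\sum_\Lambda a^2e^{-\pi Q_{Y,Y}}\,dY\le\Theta(Y_0,Y_0)\le C\,\#K(Y_0,R,\rho)/Y_0,
\]
where the last step uses \eqref{eq:cover}. Let $x$ be a point of our set with $a\ne0$. Then $k/|a|\ge Y_0$, and $x\in2kK(Y,R,\rho)$ for $k/|a|\le Y\le2k/|a|$. So $x$ contributes at least $|a|/C_k$ to the integral.
\end{proof}

\begin{proposition}\label{prop:sum}
Let $r$ run through the classes of $\cR_E$ with $|a|\le|b|$.
\begin{enumerate}
\item $\sum|a|(1+|c|)^{-4}\le C$.
\item If $e_2+ie_3=\sigma$ and $X$ is Brjuno, then $\sum_{c\ne0}|a|\log^+(1/|c|)\le C$.
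\end{enumerate}
\end{proposition}

\begin{proof}
(1) It suffices to bound by $CR^{4-\epsilon}$ the sum of $|a|$ over the classes with $R/2\le1+|c|\le R$. If $|a|>1$, then $R/C\le|r|\le CR^2$ and $|a|\le CR^2/|r|$. By Lemma \ref{lem:count} with $\vartheta\asymp R/H$, such classes with $|r|\asymp H$ contribute at most $CR^4H^{-\epsilon}$. Now sum over dyadic $H$.

Each remaining class has a dyadic scale $Y\ge1$, with $1/2Y<|a|\le1/Y$. It lies in $kK_Y$, where $K_Y=K(Y,R,R)$ and $k=2B+2$. Put $L=R^\epsilon$. Let $Y_0\le\infty$ be the first scale at which $L^{-1}K_Y$ contains no non-isotropic lattice vector. By Lemmas \ref{lem:dich} and \ref{lem:theta}, the scales $Y\ge Y_0$ contribute at most $CL^{b_2}R^2\le CR^3$.

For $Y<Y_0$, choose such a vector $z_Y$, and replace each $r$ of scale $Y$ by the points $r+jz_Y$ with $0\le j\le L/4$. They lie in $(k+1)K_Y$ and satisfy $1/4Y\le|a|\le2/Y$. Each lattice point arises a bounded number of times. By Lemma \ref{lem:theta}, these scales contribute at most $C\,\#K_1/L\le CR^{4-\epsilon}$.

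(2) For $\rho\le1$, let $f(\rho)\le C$ be the sum of $|a|$ over the classes with $0<|c|\le\rho$. We must bound $\int_0^1f(\rho)\,d\rho/\rho$. Suppose $f(\rho)>t>0$. Choose a class $r_0$ in this sum for which $|a|$ is at least half its supremum. Put $Y_0=1/|a(r_0)|\ge1/C$ and $K=kK(Y_0,1,\rho)$. Then $r_0\in K$, and $t\le C\,\#K/Y_0$ by Lemma \ref{lem:theta}.

Let $V$ be the span of $K\cap\Lambda$, and $H$ the covolume of $V\cap\Lambda$. Blichfeldt's inequality gives $\#K\le C\operatorname{vol}(K\cap V)/H$. By Minkowski's second theorem, $V$ is spanned by lattice vectors of length at most $CH$. One of them, say $x$, has $c(x)\neq0$. Now $K\cap V$ lies within bounded distance of a segment of length $CY_0$, and in a slab of $V$ of width $C\rho|x|/|c(x)|$. Hence
\[
t\le\frac CH\min\Big(1,\frac{\rho|x|}{|c(x)|}\Big).
\]
So $|x|\le C/t$ and $|c(x)|\le C\rho/t$, whence $\rho\ge t\,\varepsilon(C/t)/C$. It follows that
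\[
\int_0^1f(\rho)\frac{d\rho}\rho\le\int_0^C\log\frac C{t\,\varepsilon(C/t)}\,dt,
\]
which is finite by the Brjuno condition.
\end{proof}

\section{Walls and cusps}\label{sec:poincare}

\begin{theorem}\label{thm:poincare}
There is a constant $C_0$, depending only on the deformation class, such that $m\le C_0\Pi$ on every slice.
\end{theorem}

Before the proof, we estimate $m$ near singular points and in cusps.

Let $X^\pm\in\cM$ have the same period $P_0$, and K\"ahler cones adjacent along $r^\perp$. Let $\cX^\pm\to S$ be their Kuranishi families, over a small neighborhood $S$ of $P_0$. By Theorem \ref{thm:torelli} and local finiteness, there are marked isomorphisms $f_t\colon X_t^+\to X_t^-$ for $t\notin r^\perp$. Choose smooth families of Ricci-flat forms $\omega_t^\pm$. For $\kappa\in\Lambda_\bR$, let $\theta_t^\pm(\kappa)$ be the harmonic representative of the $(1,1)$-part of $\kappa$, and write
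\[
f_t^*\theta_t^-(\kappa)-\theta_t^+(\kappa)=dd^cv_t(\kappa),\qquad\textstyle\int v_t(\kappa)\,d\mu=0 .
\]
The function $v_t(\kappa)$ is linear in $\kappa$ and independent of $f_t$. Other choices of $\omega_t^\pm$ change it by $O(1)$. Put $c_t=q(\sigma_t,r)$.

\begin{lemma}\label{lem:wall}
There is a number $\lambda$, locally bounded as $P_0$ varies in $S\cap r^\perp$, such that
\[
\limsup_{t\to P_0}\frac{\|v_t(\kappa)\|_\infty}{\log(1/|c_t|)}=\lambda\,|q(\kappa,r)| .
\]
\end{lemma}

\begin{proof}
The graphs of the marked isomorphisms have bounded volume. By Bishop's theorem, they lie in a compact subset of the relative cycle space of $\cX^+\times_S\cX^-$, after shrinking $S$. So they form a subanalytic family. The function $t\mapsto\min_{f_t}\|df_t\|_\infty$, computed in finitely many charts, is then subanalytic. It is locally bounded off $r^\perp$, since marked isomorphisms deform. By \L ojasiewicz's inequality \cite{BM88}, $f_t^*\omega_t^-\le C|c_t|^{-k}\omega_t^+$ for some $k$.

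Let $\kappa$ be K\"ahler on $X^-$. Then $v_t(\kappa)$ differs by $O(1)$ from a function $v$ with $-C\omega_t^+\le dd^cv\le C|c_t|^{-k}\omega_t^+$. The lower bound gives $v\le C$, and the H\"ormander--Skoda estimate $\int e^{-v/C}d\mu\le C$. The two bounds together give $|\nabla v|\le C|c_t|^{-k}$. Hence $\|v\|_\infty\le C\log(1/|c_t|)$ on a neighborhood of $P_0$. By linearity, the same holds for all $\kappa$.

So the $\limsup$ is a seminorm in $\kappa$, locally bounded in $P_0$, and it vanishes on $P_0$. We saw that $v_t(\kappa)$ is bounded above if $\kappa$ is K\"ahler on $X^-$. Symmetrically, it is bounded below if $\kappa$ is K\"ahler on $X^+$. A class on the common face is a limit of classes of either kind. Thus the seminorm vanishes on this face, and so on $r^\perp$.
\end{proof}

If $P^\perp\cap\Lambda=\bZ r$, there are only two chambers, so $\lambda=\lambda(P,r)$ is well defined and $\Gamma$-invariant. For $b_2\ge5$, the stabilizer of $r$ acts ergodically on the periods $P\perp r$, by Moore's theorem; cf.~\cite{Ver15}. For $b_2=4$, these periods form a compact set. Since $\cR/\Gamma$ is finite, there is a $\lambda_0>0$ such that $\lambda(P,r)\le\lambda_0$ for every $r$ and almost every $P\perp r$. Call such $P$ \emph{good}.

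Call $E$ \emph{generic} if, for each $r\in\cR_E$, almost every plane in $W_r$ is good. Then $W_r^\perp\cap\cR=\{\pm r\}$. By Fubini's theorem, almost every slice is generic.

\begin{lemma}\label{lem:pole}
If $E$ is generic, then $\limsup_{O\to W_r}d(O,W_r)\,m(O)\le4\lambda_0w_r$.
\end{lemma}

\begin{proof}
Choose a small $l>0$ such that no other singular point is within $10l$ of $W_r$. Consider a geodesic $P$ at distance $\delta\in(0,l]$ from $W_r$, with closest point at time $0$. Then $|c|=w_r\sinh\delta$. Apply Lemma \ref{lem:wall} and \eqref{eq:H} to $\kappa=\dot\kappa_0$, using the metrics at the times $\pm2l$. Since $U\ge-C$ by Lemma \ref{lem:green}, we obtain
\begin{equation}\label{eq:line}
\max_{x\in M}\int_{-2l}^{2l}|U_s(x)|\,ds\le C\log(1/\delta).
\end{equation}
The constant is uniform, because the planes in $W_r$ form a compact set. As $P$ tends to a good plane of $W_r$, it may be replaced by $\lambda_0w_r+o(1)$.

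Let $\rho=d(O,W_r)<l/2$, and let $\gamma$ be the geodesic from $O$ through $W_r$. By continuity of $m$, we may assume that $\gamma$ is good. All points of the closed ball $B(O,l)$ are visible, except those of $\gamma([\rho,l])$. A geodesic through $O$ at angle $\vartheta$ with $\gamma$ has $\sinh\delta=\sinh\rho\sin\vartheta$. By \eqref{eq:line}, the mean of $p_O$ on the boundary sphere is $O(\log(1/\rho))$. Moreover, $U$ is bounded away from $W_r$. So as $\vartheta\to0$, uniformly for $\rho/2\le s\le l$,
\[
p_O\le\big(\lambda_0w_r\sinh\rho+o(1)\big)\frac{\log(1/\vartheta)}{\sinh^2s}.
\]
The function
\[
h(W)=\lambda_0w_r\rho\int_{\rho/2}^{2l}t^{-2}\coth d(W,\gamma(t))\,dt
\]
is positive and harmonic off $\gamma([\rho/2,2l])$, and tends to infinity on this segment. Near $\gamma([\rho,l])$, it is asymptotic to $2\lambda_0w_r\rho\,s^{-2}\log(1/\vartheta)$. Hence $(p_O-h)^+$ vanishes near the segment, and by Proposition \ref{prop:p} it is subharmonic on the whole ball. Thus
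\[
m(O)/2\le h(O)+O(\log(1/\rho))=(2\lambda_0w_r+o(1))/\rho.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cusp}
Let $E$ be rational, let $0\ne\ell\in E\cap\Lambda$ be isotropic, and let $y=1/|q(\ell,e_0)|$ be the height on $\bH_E$. Then $m\le Cy^2\log y$ for large $y$.
\end{lemma}

\begin{proof}
The point $W_r$ has height $w_r/|q(\ell,r)|\le\sqrt B$. Let $\Sigma$ be the horosphere $y=\sqrt B+1$, which is compact modulo the stabilizer of $E$ and $\ell$. At a point of $\Sigma$, write $\omega_u$ and $d_u$ for the K\"ahler form and the operator $d^c$ attached to a direction $u$. Let $u_0$ be the upward direction. The upward ray is regular, so the class $u_0+e_0\in\bR\ell$ is nef. By \cite[Thm.~1.2]{EM26}, it comes from a Lagrangian fibration. Hence $\omega_{u_0}+\eta+dd_{u_0}\chi\ge0$ for some smooth $\chi$. The fibration deforms wherever $\ell$ stays of type $(1,1)$ \cite{Mat16}. So we can take $\|\chi\|_{C^2}\le C$ uniformly on $\Sigma$.

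If $|u-u_0|\le e^{-2T}/C$, then
\[
e^{-T}\omega_u+\sinh T\,(\omega_u+\eta+dd_u\chi)
\]
is a K\"ahler form in the class $\kappa_T$ of the geodesic with direction $u$. By Lemma \ref{lem:green}, $|F_T|\le Ce^T$ and $U_s\ge-Ce^s$. Then \eqref{eq:F} gives $\int_0^{T-1}|U_s|\,ds\le CTe^T$ at every point of $M$.

Let $O$ have height comparable to $y$. A geodesic leaving $O$ within an angle $1/C'y$ of the downward vertical meets $\Sigma$ after time $\log y+O(1)$, within an angle $O(1/C'y^2)$ of the vertical. For large $C'$, the previous estimate applies to it. So on this cone, for $s\le1$,
\[
p_O\le CA/s,\qquad A\coloneqq y\log y .
\]

Now let $O_0$ have height $y$, and put $l=1-d(\cdot,O_0)$. Let $O$ maximize $lm$ on $B(O_0,1)$, and write $l$ for $l(O)$, which we may assume positive. For $\rho<l$, we have $2p_O\le m(O)/(1-\rho/l)$ on $B(O,\rho)$. The cone contains a ball of radius $\rho/Cy$ centered at distance $\rho/3$ from $O$. Consider the shell between this ball and the concentric ball of radius $2\rho/3$. Seen from $O$, its inner boundary has harmonic measure at least $\tau=1/Cy$. By Proposition \ref{prop:p},
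\[
m(O)\le\frac{1-\tau}{1-\rho/l}\,m(O)+\frac{C\tau A}\rho .
\]
Taking $\rho=\tau l/2$, we get $m(O_0)\le l\,m(O)\le CA/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
Let $W_*$ be a singular point of a slice $E$. Fix a closed ball about $W_*$ with no other singular point, and move it to nearby generic slices $E'$. Its singular points in $E'$ come from the finitely many $r\perp W_*$. By Lemma \ref{lem:pole}, the function
\[
m-5\lambda_0\sum_{r\perp W_*}w_rG_2(d(\cdot,W_r)),
\]
computed in $E'$, tends to $-\infty$ at these points. On the boundary, it is bounded uniformly in $E'$. By Proposition \ref{prop:U}, it is uniformly bounded above. Letting $E'\to E$, we see that $m-6\lambda_0\Pi\to-\infty$ at $W_*$.

Suppose that $E$ is rational. Its stabilizer in $\Gamma$ acts on $\bH_E$ with finite covolume. Consider the Eisenstein series $\Phi=\sum_\ell|q(\ell,e_0)|^{-3}$, over the primitive isotropic $\ell\in E\cap\Lambda$. It satisfies $\Delta\Phi=3\Phi$. For $t>0$, the invariant function $m-6\lambda_0\Pi-t\Phi$ tends to $-\infty$ at the singular points and, by Lemma \ref{lem:cusp}, in the cusps. So it attains its maximum, which is at most $0$ by Proposition \ref{prop:U}. Hence $m\le6\lambda_0\Pi$. Rational slices are dense and both sides are continuous, so this holds on every slice.
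\end{proof}

\section{Transcendental abundance}\label{sec:main}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:class}]
Take $e_1=[\omega]$, $e_2+ie_3=\sigma$, and $W_0=\langle e_1,e_2,e_3\rangle$. For a unit normal $e_0$, let $[0,T_*)$ be the interval of $T\ge0$ for which $\kappa_T$ is K\"ahler on $X$. Then $\varphi_{\kappa_T}=F_T$. Every K\"ahler class is a multiple of some $\kappa_T$. If $\alpha\ne0$ lies on the boundary of the K\"ahler cone, then $\alpha+t\omega$ corresponds to a fixed $e_0$ and to $T\to T_*$.

The kernel $e^{-T}\sinh(T-s)$ increases with $T$, and is at most $k(s)\coloneqq e^{-s}\min(1,T_*-s)$. By \eqref{eq:F}, $\|e^{-T}F_T\|_\infty\le\int_0^{T_*}k(s)\,m(W_s)\,ds$. If this integral is finite, then $e^{-T}F_T$ converges uniformly as $T\to T_*$. By Theorem \ref{thm:poincare}, it suffices to bound $\sum_{r\in\cR_E}J_r$, where
\[
J_r\coloneqq w_r\int_0^{T_*}k(s)\,G_2(d(W_s,W_r))\,ds .
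\]
Since $q(r,\dot\kappa_s)=(e^sa-e^{-s}b)/2$, we have $\cosh d(W_s,W_r)=\cosh\delta_r\cosh(s-s_r)$, with
\[
e^{2s_r}=|b/a|,\qquad\sinh\delta_r=|c|/w_r,\qquad w_re^{-s_r}=|a|/\cosh\delta_r .
\]

If $|a|>|b|$, then $d(W_s,W_r)$ increases for $s\ge0$. These classes contribute at most $\Pi(W_0)\le C$. If $|a|\le|b|$ and $c\ne0$, integrating over the whole line gives
\begin{equation}\label{eq:J}
J_r\le C|a|\Big(\cosh^{-4}\delta_r+\log^+\frac{w_r}{|c|}\Big)\le C|a|\Big((1+|c|)^{-4}+\log^+\frac{w_r}{|c|}\Big).
\end{equation}
If $|a|\le|b|$ and $c=0$, then $W_r$ lies on the ray, so $s_r\ge T_*$. The factor $T_*-s$ cancels the pole of $G_2$, and $J_r\le C|a|$.

Call $r\in\cR_E$ \emph{close} if $|a|\le|b|$ and $0<|c|<w_r$. By Proposition \ref{prop:sum}(1),
\[
\sum J_r\le C+C\sum_{r\text{ close}}|a|\log\frac{w_r}{|c|},\qquad\sum_{r\text{ close}}|a|\le C,
\]
with $C$ independent of $e_0$. Theorem \ref{thm:main} now follows from Proposition \ref{prop:sum}(2).

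In Theorem \ref{thm:class}, we have $\alpha=e_1+e_0$ and $T_*=\infty$. Thus $q(\alpha,r)=a$ and $q(\omega,r)=(a+b)/2$. If $\beta_r\ne0$, then $|c|^2<|ab|/2$, and $r$ is close. Conversely, a close class has $w_r^2\le|ab|\le2w_r^2\le2B$. Outside a finite set independent of $e_0$, it therefore has $s_r\ge1$. With the sign chosen so that $b>0$, this gives
\begin{equation}\label{eq:close}
|q(\alpha,r)q(\omega,r)|\asymp w_r^2,\qquad\beta_r=2|a|\log\frac{w_r}{|c|}+O(|a|).
\end{equation}
So $\sum J_r\le C(1+\cB(\alpha))$.
\end{proof}

\begin{remark}
If $\alpha$ is proportional to a rational class, then $|a|$ is bounded below on $\cR_E$. Hence only finitely many classes are close, and $\cB(\alpha)$ is a finite sum.
\end{remark}

\section{Converse for K3 surfaces}

From now on $n=1$, $q$ is the intersection form, and $\mu=\omega_s^2$. The function $\cD=\int|\nabla U|^2d\mu$ can then be computed exactly.

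\begin{lemma}\label{lem:energy}
We have $\Delta\cD=15\cD$ at regular points. Along a regular segment,
\[
\int|\nabla F_T|_{\omega_0}^2\,d\mu=3\int_0^T\sinh^2(T-s)\sinh s\;\cD(W_s)\,ds .
\]
\end{lemma}

\begin{proof}
We have $D_i|\nabla U|^2=2g(\nabla D_iU,\nabla U)+g(I_iN\nabla U,\nabla U)$. Vector fields $I_j\nabla f$ are divergence-free. So \eqref{eq:GH} and \eqref{eq:U} give
\[
D_i\cD=\tfrac53\int g(\nabla D_iU,\nabla U)\,d\mu=\tfrac53\int(D_iU)|\eta|^2d\mu .
\]
Since $\eta$ is anti-self-dual, $\eta^2=-\frac12|\eta|^2\mu$ and $N^2=-\frac12|\eta|^2$. The first relation gives $D_i|\eta|^2=-2\langle\eta,dd_iU\rangle$. Integrating by parts and using \eqref{eq:GH},
\begin{align*}
\sum_i\int(D_iU)\,D_i|\eta|^2d\mu&=2\sum_i\int g(I_i\nabla D_iU,N\nabla U)\,d\mu=3\int|\eta|^2|\nabla U|^2d\mu,\\
\sum_i\int(D_i^2U)|\eta|^2d\mu&=9\cD-3\int|\eta|^2|\nabla U|^2d\mu .
\end{align*}
Adding these proves the first assertion.

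For a closed $(1,1)$-form $\theta$, put $\theta_f=\theta+dd^cf$ and $\cE(\theta,f)=\int f(\theta^2+\theta\,\theta_f+\theta_f^2)$. The variation of $\cE$ is $3\int\dot f\,\theta_f^2+3\int f(\theta+\theta_f)\dot\theta$. For $\kappa\in\langle e_0,e_1\rangle$, let $f=\int_0^Tq(\kappa,\dot\kappa_s)U_s\,ds$. By \eqref{eq:H},
\[
\cE(H_0(\kappa),f)=3\int_0^Tq(\kappa,\dot\kappa_s)\int_MU_sH_s(\kappa)^2\,ds=-\tfrac32\int_0^Tq(\kappa,\dot\kappa_s)^3\,\cD(W_s)\,ds .
\]
Differentiate at $\kappa=\kappa_T$ in the direction $\kappa_0$. The left side gives $3\int F_T\,dd^cF_T\wedge\omega_0=-\frac32\int|\nabla F_T|^2d\mu$, since $F_T$ and $\psi_T$ have mean zero. The formula follows.
\end{proof}

\begin{proposition}\label{prop:exact}
On every slice,
\[
\cD(W)=\frac1{6\pi}\sum_{r\in\cR_E}w_r^3\,G_4\big(d(W,W_r)\big).
\]
\end{proposition}

\begin{proof}
By continuity, we may assume that $E$ is generic. Since $\cD\ge0$, B\^ocher's theorem gives $\cD=A_rG_4(d(\cdot,W_r))+O(1)$ near $W_r$, for some $A_r\ge0$. We compute $A_r$.

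Take a good geodesic $P_0$ through $W_r$. Let $\kappa^\pm$ be the K\"ahler classes at distance $1$ on either side, and put $\nu=|q(\kappa^\pm,r)|=w_r\sinh1$. The periods $P_t\subset E$ orthogonal to $\kappa^-$ form a disk transverse to $r^\perp$. Over this disk, $\cX^+$ and $\cX^-$ differ by the Atiyah flop of the $(-2)$-curve \cite{BR75}. Let $Q\simeq\mathbb P^1\times\mathbb P^1$ be the exceptional divisor of their common blow-up.

The class $\kappa^-$ has type $(1,1)$ on every fiber, so it is represented by closed $(1,1)$-forms on $\cX^\pm$. The two pullback classes differ by $\nu[Q]$, and $H^1(\mathcal O)=0$ on the blow-up. Consider the segment of length $2$ of $P_t$ which passes near $W_r$ and ends at $P_t\oplus\bR\kappa^-$. By Poincar\'e--Lelong, its potential is
\[
F=\frac\nu{2\pi}\log|s_Q|+O(1),
\]
where $s_Q$ is a section defining $Q$. Thus $F/\log|t|$ is bounded. It tends to $\nu/2\pi$ on the open part of $Q$, and to $0$ on the rest of the central fiber. The form $dd^cF\wedge\omega_t^+$ is the restriction of a smooth form on the blow-up, whose integral over $Q$ is $\nu^2$. Therefore
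\[
\int|\nabla F|^2d\mu=-2\int F\,dd^cF\wedge\omega_t^+\sim\frac{\nu^3}\pi\log\frac1{|t|}.
\]
The distance from $P_t$ to $W_r$ is comparable to $|t|$. By Lemma \ref{lem:energy}, the left side is $(6A_r\sinh^31+o(1))\log(1/|t|)$. Hence $A_r=w_r^3/6\pi$.

By the minimum principle, $\cD$ dominates every finite partial sum of the series. So the difference $h$ of the two sides is a nonnegative solution of $\Delta h=15h$ on all of $\bH_E$. Its mean on the sphere of radius $t$ about a regular point $O$ is $h(O)\sinh4t/(4\sinh t)$. On the other hand, $h\le\cD=\int U|\eta|^2d\mu\le2C_0\Pi$. As $\Delta\Pi\le3\Pi$ in the sense of distributions, the mean of $\Pi$ is at most $\Pi(O)\cosh t$. Letting $t\to\infty$ gives $h(O)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
We use the notation of \S\ref{sec:main}. By Lemma \ref{lem:energy}, the Dirichlet energy of $e^{-T}F_T$ increases to
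\[
\mathcal I=\tfrac34\int_0^\infty e^{-2s}\sinh s\;\cD(W_s)\,ds .
\]
Insert Proposition \ref{prop:exact}. The term of $r$ is at most $Cw_r^2J_r$. If $r$ is close and $s_r\ge1$, integration over $[s_r,s_r+1]$ shows that it is at least $C^{-1}w_r^2|a|\log(w_r/|c|)$. By \eqref{eq:J}, \eqref{eq:close} and Proposition \ref{prop:sum}(1),
\begin{equation}\label{eq:I}
1+\mathcal I\asymp1+\sum_r|q(\alpha,r)q(\omega,r)|\,\beta_r,
\end{equation}
uniformly in $\alpha$. This is the equivalence in (1).

Since $\Delta_{\omega_0}F_T\ge-2\cosh T$, we have $\int|\nabla F_T|^2d\mu\le2\cosh T\osc F_T$. If $H_0(\alpha)+dd^c\chi\ge0$ with $\chi$ bounded, then $H_0(\kappa_T)+\sinh T\,dd^c\chi\ge0$. Lemma \ref{lem:green} gives $\osc F_T\le Ce^T$, so $\mathcal I<\infty$. This completes (1).

If $E$ is rational, the numbers $w_r^2$ have bounded denominators, so they are bounded below. By \eqref{eq:close}, the series in (1) then converges exactly when $\cB(\alpha)$ does. With Theorem \ref{thm:class}, this proves (2).

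In (3), $q(\sigma,r)\ne0$ for all roots, every class $e_1+e_0$ is nef, and \eqref{eq:uniform} bounds $\mathcal I$ independently of $e_0$. We may assume that $|q(\sigma,r)|<1$ and that $q(\omega,r)$ is large and positive. Choose $e_0$ so that $r\in E$ and $q(r,e_0)<0$. Then $r$ is close, $w_r^2=2$, and $|a|\asymp1/|r|$. The single term of $r$ in \eqref{eq:I} gives $\log(1/|q(\sigma,r)|)\le C|r|$.
\end{proof}

\begin{remark}
In case (2), the criterion reads $\sum e^{-s_r}\log^+(1/\delta_r)<\infty$, where the ray passes at time $s_r\geq0$ at distance $\delta_r$ from $W_r$. If $E$ contains a root, the rays through singular points are dense, so this series diverges for a residual set of rays. Thus the arithmetic hypotheses of Theorems \ref{thm:main} and \ref{thm:class} cannot be removed.
\end{remark}

\end{document}
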